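\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sref}[1]{\S~\ref{#1}}

\begin{document}

\title{Replica symmetry breaking for\\ minimum Steiner trees in random networks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Put independent exponential weights on the edges of the complete graph on $n$ vertices, and consider the lightest tree connecting $\alpha n$ specified vertices. When $\alpha=1$ this is the minimum spanning tree, which repairs the loss of an edge by a single exchange. We prove that for every sufficiently small $\alpha>0$, deleting a random edge of the minimum Steiner tree changes a positive fraction of the tree, with probability bounded away from~$0$. It follows that the decorrelation hypothesis of the replica-symmetric cavity method is false for this problem, and that the optimal tree is chaotic when a $1/n$ fraction of the weights is resampled. Moreover, with high probability there are trees whose weight is within $n^{-1/3}$ of the optimum and which differ from the optimal tree in linearly many edges. Thus Aldous's asymptotic essential uniqueness fails, and near-optimal Steiner trees in this model do not have the predicted scaling exponent~$3$. Essential uniqueness also fails for trees of depth at most $\log_2\log n+\omega(1)$.
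\end{abstract}

\section{Introduction}

We study how the minimum Steiner tree in a randomly weighted complete graph responds to small changes in the graph. For the spanning tree and assignment problems the optimum is stable, and this stability is the basis of the cavity method of statistical physics. The Steiner tree has been expected to behave in the same way. We show that it does not when the terminals are a small fraction of the vertices: the loss of one edge can rearrange a positive fraction of the tree.

\subsection{Definitions}

The edges of the complete graph $K_n$ carry independent $\Exp(1)$ weights $w_e$. The vertices $1,\dots,m$ are \emph{terminals}, where $m=\lfloor\alpha n\rfloor$ and $0<\alpha<1$ is fixed. A \emph{Steiner tree} is a subtree of $K_n$ containing every terminal. We identify a tree $S$ with its set of edges, and write $V(S)$ for its vertex set and $\wt(S)$ for its weight. The distance between two trees is the size of their symmetric difference $S\sd S'$.

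Let $T$ be the minimum Steiner tree, which is almost surely unique, and let $W=\wt(T)$. For an edge $e$ of $K_n$, let $T_e^-$ be the lightest Steiner tree avoiding $e$, and $T_e^+$ the lightest one containing~$e$. For a set $F$ of edges, the \emph{gain} $\gamma_F\ge0$ is the amount by which $W$ drops when the weights of the edges in $F$ are set to~$0$. We write $\gamma_e$ for $\gamma_{\{e\}}$. ``With high probability'' (w.h.p.) means with probability tending to $1$ as $n\to\infty$.

\subsection{Steiner trees on random graphs}

For spanning trees, Frieze \cite{Frieze} proved that $W\to\zeta(3)$. At the other extreme, Bollob\'as, Gamarnik, Riordan and Sudakov \cite{BGRS} proved that if $2\le m=o(n)$, then w.h.p.
\begin{equation}\label{bgrs}
W=(1+o(1))\,\frac{m-1}{n}\log\frac nm .
\end{equation}
For $m$ proportional to $n$, Angel, Flaxman and Wilson \cite{AFW} showed that a depth bound of $\log_2\log n+\omega(1)$ costs asymptotically nothing, while a bound of $\log_2\log n-\omega(1)$ makes the weight diverge. Both \cite{BGRS} and \cite{AFW} ask how the weight depends on~$\alpha$.

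For the spanning tree and the assignment problem, the limiting weight can be found by solving a recursion on an infinite tree \cite{AldousSteele,Aldous}. In these problems the optimum near a typical vertex is insensitive to what happens far away. Our main result is that the minimum Steiner tree lacks this property.

\begin{theorem}\label{main}
There is an $\alpha_0>0$ such that for each $\alpha\in(0,\alpha_0]$ there is a $\delta>0$ with the following property. For all large $n$, with probability at least $\delta$, at least $\delta n$ of the edges $e\in T$ satisfy
\[
|T\sd T_e^-|\ge\delta n .
\]
\end{theorem}

For the minimum spanning tree, $|T\sd T_e^-|=2$ for every $e\in T$. From Theorem~\ref{main} we deduce the usual signatures of a glassy optimization problem.

\begin{theorem}\label{glass}
For each $\alpha\in(0,\alpha_0]$ there is a $\delta>0$ such that the following hold for large~$n$.
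\begin{enumerate}
\item[(a)] If $e$ and $f$ are independent uniformly random edges of $K_n$, then
\[
\P\bigl[\,|\gamma_{\{e,f\}}-\gamma_e-\gamma_f|\ge\delta/n\,\bigr]\ge\delta .
\]
\item[(b)] Let $1/n\le s\le1$, and let $T^{(s)}$ be the minimum Steiner tree after each weight is independently resampled with probability~$s$. Then $\E|T\sd T^{(s)}|\ge\delta n$.
\item[(c)] W.h.p.\ there is a Steiner tree $S$ with $\wt(S)\le W+n^{-1/3}$ and $|S\sd T|\ge\delta n$.
\item[(d)] If $k=\log_2\log n+\omega(1)$, then w.h.p.\ there are two Steiner trees at distance at least $\delta n$ from each other, each having weight $W+o(1)$ and depth at most $k$ from a given terminal.
\end{enumerate}
\end{theorem}

Gains of single edges have order $1/n$, so part (a) says that two unrelated edges interact at leading order. The replica-symmetric cavity method assumes that they do not, and this failure is what we mean by replica symmetry breaking. In part (b) with $s=1/n$, the expected number of resampled edges of $T$ is less than~$1$.

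Part (c) concerns \emph{asymptotic essential uniqueness}, the property that every solution of weight $W+o(1)$ is within distance $o(n)$ of the optimum. Aldous \cite{Aldous} introduced this property and proved it for the assignment problem. Aldous and Percus \cite{AldousPercus} proposed to classify problems by the exponent $\beta$ for which moving distance $\delta n$ from the optimum costs about $\delta^\beta$, and suggested that $\beta$ does not depend on the details of the model. Aldous, Bordenave and Lelarge \cite{ABL} proved that $\beta=2$ for spanning trees in lattice and Euclidean models. They stated the expectation that $\beta=3$ for Steiner trees, as for matchings and the traveling salesman problem. Part (c) refutes this in the present model for small $\alpha$, since the limiting cost is $0$ for all small~$\delta$.

\begin{remark}
Disorder chaos and multiple valleys are known for several spin glasses \cite{Chatterjee,ChenPanchenko}, and replica symmetry breaking has been predicted for multi-index matchings on hypergraphs \cite{MMR}. Chatterjee and Ray \cite{ChatterjeeRay} study the stability of random optimization problems in general. We know of no earlier proof of replica symmetry breaking for a classical optimization problem on $K_n$ with independent edge weights.
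\end{remark}

\subsection{The cavity method and local algorithms}

The work in \cite{AFW} was prompted by a study of bounded-depth Steiner trees by Bayati, Borgs, Braunstein, Chayes, Ramezanpour and Zecchina \cite{Bayati}. These authors derived cavity equations, turned them into an algorithm, and conjectured that the cavity approach is exact, as it is for random matchings \cite{Aldous,Wastlund}. They saw no sign of a replica symmetry breaking instability.

Theorem~\ref{glass}(a) shows that the hypothesis behind this approach fails when $\alpha$ is small and the depth is unrestricted. This does not conflict with the experiments on complete graphs reported in \cite{Bayati}, which have $\alpha=1/2$ or $\alpha=1$. We also do not prove that the numerical value predicted for $W$ is wrong.

Suppose that an algorithm's output changes by $o(n)$ edges in expectation when a $1/n$ fraction of the weights is resampled. By Theorem~\ref{glass}(b) and the triangle inequality, its output is at expected distance at least $(\delta/2-o(1))n$ from~$T$. This covers every rule that decides each edge from a neighborhood of bounded radius in the graph of edges of weight $O(1/n)$, such as a bounded number of rounds of message passing.

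\subsection{Proof strategy}

We assume that deleting an edge typically changes only $o(n)$ edges, and reach a contradiction by counting \emph{ties}, which are weight configurations at which two Steiner trees are both optimal. The difference between two tied trees splits into subtrees that we call patches. Small subgraphs of a sparse random graph are almost acyclic, so if the difference has $o(n)$ edges, then many patches must have at most four ends. In \sref{ties} we use this to show that the total measure of these small patches is at least a constant times~$m$.

The same assumption gives an incompatible upper bound. In \sref{additivity} we show that it makes the gains from free connections to a root additive. The gain at a typical vertex then obeys a distributional inequality resembling the recursion of Derrida and Retaux \cite{DR,HMP}. In \sref{tail} we show that this inequality forces a tail of order at most $e^{-t}/t^2$ when $t$ is of order $\log(1/\alpha)$. The factor $t^{-2}$ makes small patches rare, and in \sref{counting} we find that their measure is at most a constant times $m/\log(1/\alpha)$.

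The argument can be viewed as a zero-temperature version of the instability criterion of de Almeida and Thouless \cite{AT}. We collect preliminary estimates in \sref{basic} and deduce the theorems in \sref{proofs}.

\section{Basic estimates}\label{basic}

From now on we multiply all weights by $n$, so that they are exponential with mean~$n$. We put
\[
L=\log(1/\alpha),\qquad q=40\,\alpha L,
\]
and assume that $\alpha$ is smaller than a suitable absolute constant. The letters $C$ and $c$ denote absolute positive constants. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $n\to\infty$ and may depend on~$\alpha$. If $J$ is a set of non-terminals, a superscript $J$ marks a quantity computed in the graph with $J$ removed.

\subsection{Thresholds}

As in the isolation arguments of \cite{BV}, each edge has a \emph{threshold}. We also name the set of edges that changes at the threshold:
\[
\theta_e=\wt(T_e^-)-\wt(T_e^+\setminus\{e\}),\qquad X_e=T_e^+\sd T_e^- .
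\]
None of $T_e^\pm$, $\theta_e$, $X_e$ depends on $w_e$. We have $T=T_e^+$ if $w_e<\theta_e$, and $T=T_e^-$ if $w_e>\theta_e$. Also $\gamma_e=\min((\theta_e)_+,w_e)$. Given the other weights, $e$ lies in $T$ with probability $p(\theta_e)$, where $p(\theta)=1-e^{-\theta_+/n}$. The function $np(\theta)$ is $1$-Lipschitz, and lies between $\frac12\min(\theta_+,n)$ and $\min(\theta_+,n)$.

\subsection{Reconnecting a forest}\label{reconnecting}

Let $D=2/\alpha$, and consider the graph on the terminals $3,\dots,m$ formed by the edges of weight at most~$D$. (The terminals $1$ and $2$ are reserved for later.) This is an Erd\H{o}s--R\'enyi graph with mean degree tending to $2$. Its largest component $\cC$ therefore has at least $m/2$ vertices, except with exponentially small probability \cite{OConnell}. Define
\[
R_u=D\quad(u\in\cC),\qquad R_u=\max\Bigl(D,\min_{z\in\cC}w_{uz}\Bigr)\quad(u\notin\cC).
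\]
Given that graph, $R_u$ is stochastically dominated by $D$ plus an exponential of mean $n/|\cC|$. Hence each moment of $R_u$ is bounded, uniformly in $u$ and~$n$. The next lemma is a form of the bottleneck test for Steiner trees \cite{DV}.

\begin{lemma}\label{reconnect}
Suppose that a forest contains all the terminals and has $j$ components, which contain the vertices $u_1,\dots,u_j$ respectively. Then it can be completed to a Steiner tree by adding $j-1$ edges of total weight at most $R_{u_1}+\dots+R_{u_j}$.
\end{lemma}

\begin{proof}
Add the edges of $\cC$, and the lightest edge to $\cC$ from each $u_i\notin\cC$. The result is connected and has no new vertices, so some $j-1$ of the added edges complete the forest to a tree. Since each $R_{u_i}\ge D$, the bound follows.
\end{proof}

In particular $\E W=O(n)$, and applying the lemma to $T_{uv}^+\setminus\{uv\}$ gives
\begin{equation}\label{gainbound}
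\gamma_{uv}\le R_u+R_v .
\end{equation}
The event $w_e\ge n$ has constant probability and is independent of $\theta_e$. So \eqref{gainbound} shows that each moment of $\min((\theta_e)_+,n)$ is bounded. Thus $(\theta_e)_+$ is tight, and for any given edge $e$, w.h.p.\ $T=T_e^-$ and $\gamma_e=(\theta_e)_+$.

\subsection{Concentration and size}

For $d\ge0$, let
\[
\Xi_d=\min_{S,S'}\bigl[\wt(S)+\wt(S')+(d-|S\sd S'|)_+\bigr],
\]
where the minimum is over pairs of Steiner trees. Note that $\Xi_0=2W$.

\begin{lemma}\label{conc}
$\operatorname{Var}\Xi_d\le n^{1+o(1)}$, uniformly in $d$.
\end{lemma}

\begin{proof}
Let $w^{(e)}$ be the weights with $w_e$ resampled, and let $R^*=\max_{e,u}R_u(w^{(e)})$. This is a maximum of at most $n^3$ variables with bounded moments, so $\E[(R^*)^2]=n^{o(1)}$. Fix a minimizing pair $S,S'$ for $w$. Resampling $e$ can increase $\Xi_d$ only if $e$ is one of the at most $2n$ edges of $S\cup S'$. In that case we replace $e$ in each tree using Lemma~\ref{reconnect}, and the increase is at most $4R^*+4$. The Efron--Stein inequality gives $\operatorname{Var}\Xi_d\le2n\,\E[(4R^*+4)^2]$.
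\end{proof}

Call the weights \emph{$(A,\eps,\rho)$-sparse} if every set of $s\le\rho n$ vertices spans at most $(1+\eps)s$ edges of weight at most~$A$.

\begin{lemma}\label{size}
W.h.p.\ $|V(T)|\le qn$. Moreover, for any $A\ge1$ and $\eps>0$ there is a $\rho>0$ such that w.h.p.\ the weights are $(A,\eps,\rho)$-sparse.
\end{lemma}

\begin{proof}
For all small enough $\alpha$ we have $\liminf_n\P[W\le2mL]\ge1/2$, since otherwise a diagonal sequence with $m=o(n)$ would contradict \eqref{bgrs}. By Lemma~\ref{conc}, w.h.p.\ $W\le3mL$. The expected number of trees with $s$ edges and weight at most $s/10$ is at most
\[
\binom n{s+1}(s+1)^{s-1}\frac{(s/10n)^s}{s!}\le en\,(e^2/10)^s .
\]
Summing over $s\ge m-1$, we see that w.h.p.\ $|T|\le10W\le30mL$.

For $s\le n/(eA)$, the expected number of sets of size $s$ violating sparsity is at most $(en/s)^s(eAs/n)^{(1+\eps)s}$. If $\rho$ is small, the sum of this over $1\le s\le\rho n$ is $o(1)$.
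\end{proof}

\section{Stability and additivity}\label{additivity}

\subsection{The stability hypothesis}

Until the end of \sref{counting} we assume that, along some sequence of values of $n$,
\begin{equation}\tag{S}\label{S}
\E\sum_{e\in T}|X_e|=o(n^2).
\end{equation}
All limits are taken along this sequence. The left side of \eqref{S} equals $\sum_e\E[p(\theta_e)|X_e|]$. Up to symmetry there are three types of edge, according to the number of terminal endpoints, and each type makes up a positive fraction of all edges. So \eqref{S} says that $\E[p(\theta_e)|X_e|]=o(1)$ uniformly in~$e$. Since $|X_e|\le2n$ and $np(\theta_e)$ has bounded moments, \eqref{S} is equivalent to
\begin{equation}\tag{S$'$}\label{Sp}
\P[\theta_e>\eps,\ |X_e|>\eps n]\to0\quad\text{for every $\eps>0$,}
\end{equation}
either uniformly in $e$ or for a uniformly random~$e$.

\begin{lemma}\label{resample}
Let $w'$ be obtained from $w$ by resampling all the weights at a vertex~$z$. Then $\gamma_e(w)-\gamma_e(w')\to0$ in probability, uniformly over $z$ and edges $e$ not containing~$z$.
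\end{lemma}

\begin{proof}
Resampling one edge $f$ changes $T$ by $X_f$ with conditional probability at most $2p(\theta_f)$, and otherwise leaves it unchanged. Resampling the edges at $z$ one at a time, we get $\E|T(w)\sd T(w')|=o(n)$.

An edge $e$ not containing $z$ lies in $T(w)\sd T(w')$ with probability $\E|p(\theta_e(w))-p(\theta_e(w'))|$. By symmetry this probability is shared by $\Omega(n^2)$ edges, so it is $o(1/n)$. By tightness, $\theta_e(w)_+-\theta_e(w')_+\to0$ in probability, and w.h.p.\ these two quantities are the gains.
\end{proof}

\subsection{Hubs}

Lemma~\ref{resample} concerns disjoint parts of the graph, but we need additivity for several edges sharing a root. To obtain it we give the terminals $x=1$ and $y=2$ many light edges, and call them \emph{hubs}.

For $\kappa\ge1$, let $\P_\kappa$ be the product measure in which each edge at a hub has hazard rate $\kappa/n$ on $[0,1]$ and $1/n$ on $(1,\infty)$, and the other edges are as before. The weights only decrease stochastically and $\cC$ is unaffected, so the bounds in \sref{reconnecting} hold under $\P_\kappa$, uniformly in $\kappa\le n$.

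The density of $\P_\kappa$ with respect to $\P$ is at most $\kappa^N$, where $N$ is the number of edges of weight at most $1$ at the hubs. For fixed $\kappa$ this is bounded in $L^2$. Hence any statement that holds w.h.p.\ under $\P$ also holds w.h.p.\ under $\P_\kappa$. The same is true of statements about the pair $(w,w')$ in Lemma~\ref{resample}.

For a set $B$ of non-hub vertices, let
\[
b(B)=\gamma_{\{xu\,:\,u\in B\}},\qquad b_u=b(\{u\})=\gamma_{xu}.
\]
Thus $b(B)$ is the gain from connecting $B$ to the root $x$ for free.

\begin{proposition}\label{additive}
There is a sequence $\kappa=\kappa(n)\to\infty$ with $\kappa=o(n)$ such that, under $\P_\kappa$, both \eqref{S} and Lemma~\ref{size} remain true, and the following hold.
\begin{enumerate}
\item[(i)] Let $J$ be a set of non-terminals of fixed size, and let $u_1,\dots,u_j$ be a fixed number of distinct uniformly random non-hub vertices outside~$J$. Then
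\[
b^J(\{u_1,\dots,u_j\})-\sum_{i=1}^j b_{u_i}\to0\quad\text{in probability.}
\]
\item[(ii)] For distinct uniformly random non-hub vertices $u,v$ and any $\eps>0$,
\[
\P_\kappa[v\in V(T),\ \gamma_{uv}<b_u-\eps]\to0 .
\]
\end{enumerate}
\end{proposition}

By the case $j=1$, statement (i) also holds with $b^J_{u_i}$ in place of $b_{u_i}$. In that form it involves no edges at~$J$.

\begin{proof}
Write $Y\approx Y'$ if $Y-Y'\to0$ in probability when first $n\to\infty$ and then $\kappa\to\infty$. It suffices to prove (i) and (ii) in this iterated limit. There are only countably many statements involved, so all of them then hold when $\kappa(n)$ grows slowly enough.

\emph{Moving an edge.} Fix a vertex $v\ne x$ and $\eps\in(0,1)$. Let $\mathcal B_u$ be the event that $\theta_{xu}>\eps$ and that $xu$ lies on a path from $x$ to $v$ in $T_{xu}^+$. This event is independent of $w_{xu}$. If it occurs and $w_{xu}\le\eps$, then $xu$ is the first edge of the path from $x$ to $v$ in~$T$, and this can happen for only one~$u$. Since $\P_\kappa[w_{xu}\le\eps]\ge\kappa\eps/2n$, we get
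\begin{equation}\label{onpath}
\frac1n\sum_u\P_\kappa[\mathcal B_u]\le\frac2{\kappa\eps}.
\end{equation}
Suppose that $\theta_{xu}>\eps$, that $v\in V(T_{xu}^+)$, and that $\mathcal B_u$ fails. Then replacing $xu$ by $uv$ in $T_{xu}^+$ gives a Steiner tree, so $\gamma_{uv}\ge\gamma_{xu}$.

Take $v=y$, and then exchange the roles of the two hubs. For uniformly random $u$ we obtain
\begin{equation}\label{twohubs}
\gamma_{xu}\approx\gamma_{yu}.
\end{equation}
The bound \eqref{onpath}, and hence \eqref{twohubs}, is unaffected if a fixed number of edges at $x$ are given other independent continuous weights and $u$ avoids their endpoints.

Now take $v$ uniformly random. If $b_u>\eps$, then w.h.p.\ $T=T_{xu}^-$, and $|X_{xu}|=o(n)$ by \eqref{Sp}. So the probability that $b_u>\eps$ and $v\in V(T)\setminus V(T_{xu}^+)$ tends to~$0$. Together with \eqref{onpath}, this proves (ii).

\emph{Proof of (i) for $J=\emptyset$.} Fix $\eta\in(0,1)$. Obtain $\tilde w$ from $w$ by giving the edges $xu_1,\dots,xu_{j-1}$ independent uniform weights in $[0,\eta]$. Then
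\[
\bigl|\,b(\{u_1,\dots,u_j\})-b(\{u_1,\dots,u_{j-1}\})-\gamma_{xu_j}(\tilde w)\,\bigr|\le j\eta .
\]
After averaging over $u_1,\dots,u_{j-1}$, the law of $\tilde w$ has density at most $\kappa^N(3N/\eta)^{j-1}$ with respect to $\P$, which is bounded in $L^2$.

Let $w'$ be $w$ with the weights at $x$ resampled. Since $\tilde w$ and $w$ differ only at $x$, Lemma~\ref{resample} applies to both pairs $(\tilde w,w')$ and $(w,w')$, with the edge $yu_j$. Using \eqref{twohubs} at the two ends, we get
\[
\gamma_{xu_j}(\tilde w)\approx\gamma_{yu_j}(\tilde w)\approx\gamma_{yu_j}(w')\approx\gamma_{yu_j}(w)\approx\gamma_{xu_j}(w)=b_{u_j}.
\]
Since $\eta$ is arbitrary, the claim follows by induction on~$j$.

\emph{Proof of (i) in general.} Let $B=\{u_1,\dots,u_j\}$, and now let $w'$ be $w$ with all the weights at $J$ resampled. The previous case and Lemma~\ref{resample} give
\begin{equation}\label{cavity}
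b(B)(w')\approx\sum_i b_{u_i}(w')\approx\sum_i b_{u_i}(w).
\end{equation}
For $u\notin J$, the value $R_u$ does not involve the edges at~$J$. Consider the event that $w'_{zu}>R_u$ for all $z\in J$ and $u\notin J$. On this event no optimal tree for $w'$ meets $J$, whether or not $B$ is connected to $x$ for free. Indeed, removing $J$ from such a tree and applying Lemma~\ref{reconnect} would make it lighter. So on this event $b(B)(w')=b^J(B)$.

Given $w$ and $B$, the event has probability at least $\exp[-|J|(2\kappa+\sum_uR_u)/n]$. This is bounded away from $0$ in probability, uniformly in $\kappa\le n$. Since $b^J(B)-\sum_ib_{u_i}(w)$ is determined by $w$ and $B$, statement (i) follows from \eqref{cavity}.
\end{proof}

Until the end of \sref{counting} we work under $\P_\kappa$ with this $\kappa(n)$, and drop the subscript.

\section{The tail of the gains}\label{tail}

Let $Q_n$ be the empirical distribution of the gains $b_u$ over the non-hub vertices. By \eqref{gainbound}, its mean has bounded expectation. Passing to a subsequence, we may assume that $Q_n$ converges in law to a random probability measure $Q$ on $[0,\infty)$, which almost surely has finite mean. By Proposition~\ref{additive}(i), for any $J$ of fixed size, the L\'evy distance between $Q_n^J$ and $Q_n$ tends to $0$ in probability.

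Given $Q$, define
\[
G(t)=Q((t,\infty)),\qquad H(t)=\int_t^\infty G(s)\,ds,\qquad \Sigma=\sum_i(\beta_i-\xi_i)_+ ,
\]
where the $\xi_i$ are the points of a Poisson process of rate $1$ on $(0,\infty)$ and the $\beta_i$ are independent with law~$Q$. We write $\P_Q$ for probabilities given~$Q$.

\begin{lemma}\label{recursion}
Almost surely, for all $t\ge0$,
\begin{equation}\label{DRineq}
G(t)\ge\P_Q[\Sigma>t]-2q .
\end{equation}
\end{lemma}

\begin{proof}
Fix a non-terminal $z$ and a number $A$, let $J=\{z\}$, and let $B=\{u:w_{zu}\le A\}$. W.h.p.\ $B$ contains no hub. If $z\notin V(T)$ then $W=W^J$. A free edge $xz$ lets us connect any $B'\subseteq B$ to $x$ through $z$, so in this case
\[
b_z\ge b^J(B')-\sum_{u\in B'}w_{zu}\qquad\text{for all }B'\subseteq B .
\]
The edges at $z$ are independent of the rest of the graph, and $|B|$ is tight. So Proposition~\ref{additive}(i) shows that on the event $z\notin V(T)$,
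\[
b_z\ge\sum_{u\in B}(b_u^J-w_{zu})_+-o(1)\quad\text{in probability.}
\]
This sum converges in law, jointly with $Q_n^J$ and hence with $Q_n$, to the part $\Sigma_A$ of $\Sigma$ that comes from the points $\xi_i\le A$.

Let $\Psi\ge0$ be a bounded continuous function of a probability measure. Multiply by $\Psi(Q_n)$ and average over the non-terminals $z$. W.h.p.\ at most $qn$ of them lie in $V(T)$. In the limit we get
\[
\E\bigl[\Psi(Q)\,Q([t,\infty))\bigr]\ge(1-\alpha)\,\E\bigl[\Psi(Q)\,\P_Q[\Sigma_A>t]\bigr]-q\,\E[\Psi(Q)] .
\]
Since $\Psi$ is arbitrary, almost surely $Q([t,\infty))\ge\P_Q[\Sigma_A>t]-\alpha-q$ for all rational $t$ and~$A$. Now let $A\to\infty$, take right limits in $t$, and use $\alpha\le q$.
\end{proof}

If only the largest term of $\Sigma$ mattered, \eqref{DRineq} would allow $H(t)$ to be of order $e^{-t}$. Pairs of terms force it to be smaller. The same mechanism governs the critical Derrida--Retaux model \cite{DR,HMP}.

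\begin{lemma}\label{riccati}
If $Q$ has finite mean and satisfies \eqref{DRineq}, then $H(t)\le CL^{-2}e^{-t}$ for all $t\in[L/20,L/2]$.
\end{lemma}

\begin{proof}
The positive terms of $\Sigma$ form a Poisson process with intensity $G(s)\,ds$, whose total mass $h=H(0)$ is the mean of~$Q$. We may assume $h>0$.

We first bound~$h$. The number of terms exceeding $h/2$ is Poisson with mean $H(h/2)\ge h/2$, and four such terms make $\Sigma>2h$. On the other hand $G(2h)\le1/2$ by Markov's inequality. So a Poisson variable of mean $h/2$ is at least $4$ with probability at most $1/2+2q$. This implies $h\le10$.

We have $\Sigma>t$ if some term exceeds $t$. We also have $\Sigma>t$ if there are exactly two positive terms, each at most $t$, whose sum exceeds~$t$. These events are disjoint, so
\begin{equation}\label{twoterms}
G(t)\ge1-e^{-H(t)}+\tfrac12e^{-h}I(t)-2q,\qquad I(t)=\iint\limits_{s,s'\le t<s+s'}G(s)G(s')\,ds\,ds' .
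\end{equation}
Let $U(t)=e^t(e^{H(t)}-1)$. Since $H'=-G$ and $0\le H\le10$, inequality \eqref{twoterms} gives, for almost every $t$,
\begin{equation}\label{Uprime}
-U'(t)=e^{t+H(t)}G(t)-U(t)\ge c\,e^tI(t)-Cqe^t .
\end{equation}
For $t\le L/2$ we have $qe^t\le40L\sqrt\alpha$, which for small $\alpha$ is much less than $L^{-4}$.

Fix $t_1\in[L/20,L/2]$. As $H(t_1)\le e^{-t_1}U(t_1)$, it suffices to show that $U(t_1)\le CL^{-2}$. So suppose that $U(t_1)\ge L^{-2}$. Integrating \eqref{Uprime}, we get $U(s)\ge U(t)-CL\sqrt\alpha$ for $s\le t\le t_1$. Hence $U\ge\frac12L^{-2}$ on $[0,t_1]$, and $U(s)\ge\frac12U(t)$ for $s\le t\le t_1$. For such $s$ and $t$, \eqref{twoterms} gives
\[
G(s)\ge e^{-H(s)}e^{-s}U(s)-2q\ge c\,e^{-s}U(t).
\]
Therefore
\[
I(t)\ge c\,U(t)^2\iint\limits_{s,s'\le t<s+s'}e^{-s-s'}\,ds\,ds'\ge c\,U(t)^2\,(t-1)e^{-t}.
\]
Substituting in \eqref{Uprime} and absorbing the error term, we obtain $-U'(t)\ge c\,(t-1)U(t)^2$ on $[2,t_1]$. Thus $1/U(t_1)\ge c\int_2^{t_1}(t-1)\,dt\ge cL^2$.
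\end{proof}

The integral $\int_t^{t+A}Q((s,\infty))\,ds$ is continuous in $Q$ and $1$-Lipschitz in $t$. So the two lemmas have the following consequence for finite $n$.

\begin{corollary}\label{tailbound}
There is an absolute constant $C_0\ge1$ such that, with $\sigma=C_0L^{-2}$, the following holds. For any fixed $A$ and any set $J$ of non-terminals of fixed size, w.h.p.
\begin{equation}\label{tb}
\int_t^{t+A}Q_n^J((s,\infty))\,ds\le\sigma e^{-t}\qquad\text{for all }t\in[L/20,L/2].
\end{equation}
\end{corollary}

\section{Ties}\label{ties}

\subsection{A measure on ties}

Let $\phi_e$ be the density of $w_e$. Take distinct Steiner trees $S,S'$ and an edge $e\in S\sd S'$. The hyperplane $\wt(S)=\wt(S')$ is parametrized by the weights other than $w_e$, and we give it the measure
\[
\prod_f\phi_f(w_f)\prod_{f\ne e}dw_f .
\]
The equation of the hyperplane has coefficients $0$ and $\pm1$, so every choice of $e$ gives the same measure. Restrict it to the positive weights for which $S$ and $S'$ are both optimal, and sum over ordered pairs $(S,S')$. This defines a measure $\nu$ on \emph{ties} $(S,S',w)$, which is symmetric in $S$ and~$S'$. We write $\nu[\,\cdot\,]$ for integrals against it.

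Fix $e$ and the other weights. Almost surely there is no tie with $e\in S'\setminus S$ if $\theta_e\le0$. If $\theta_e>0$ there is exactly one, namely $S=T_e^-$, $S'=T_e^+$, $w_e=\theta_e$. Any property $\A_e$ of this tie is an event determined by the weights other than $w_e$, and we have the mass transport formula
\begin{equation}\label{transport}
\nu\bigl[\#\{e\in S'\setminus S:\A_e\}\bigr]=\sum_e\E[\phi_e(\theta_e);\ \theta_e>0,\ \A_e].
\end{equation}
We call this quantity the \emph{mass} of the edges with the property.

Edges at the hubs have total mass at most $2\kappa=o(n)$, and all other edges have $\phi_e\le1/n$. In particular $\nu[|S'\setminus S|]\le n$ for large~$n$. By tightness of the thresholds, the edges heavier than $A$ have mass at most $\eps n$ if $A$ is large enough in terms of~$\eps$. The next lemma says that properties which are rare in $T$ also have small mass.

\begin{lemma}\label{rare}
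Let $0<\eta<1$. If $\E\,\#\{e\in T:w_e\le1,\ \A_e\}\le\eta^2n$, then the edges with property $\A_e$ have mass at most $5\eta n+o(n)$.
\end{lemma}

\begin{proof}
Let $e=uv$ be an edge containing no hub. We first show that
\begin{equation}\label{smalltheta}
\P[0<\theta_e\le\eta]\le6\eta .
\end{equation}
Note that $\sum_{f\ni u}\P[w_f\le\eta]\le2\eta$. Suppose that $0<\theta_e\le\eta$. If both $u$ and $v$ lie in $T_e^-$, we may exchange $e$ for an edge $f$ of $T_e^-$ at $u$, so $w_f\le\theta_e\le\eta$. This has probability at most $2\eta$.

Otherwise, say $u\notin V(T_e^-)$. Then $u$ is a non-terminal and $\wt(T_e^-)=W^{\{u\}}$. Also $u$ is not a leaf of $T_e^+$, since $\theta_e>0$. So $\theta_e$ equals
\[
g=W^{\{u\}}-\min\wt(S\setminus\{e\}),
\]
where the minimum is over Steiner trees $S\ni e$ in which $u$ has degree at least~$2$. Adding $\eta$ to every weight at $u$ reduces $g$ by at least~$\eta$. As the densities are non-increasing, it changes the law of the weights by at most $2\eta$ in total variation. Hence $\P[g>\eta]\ge\P[g>0]-2\eta$, that is, $\P[0<g\le\eta]\le2\eta$. The case $v\notin V(T_e^-)$ is the same, and \eqref{smalltheta} follows.

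By \eqref{smalltheta}, thresholds in $(0,\eta]$ contribute at most $3\eta n+o(n)$ to \eqref{transport}. For larger thresholds, independence of $w_e$ gives
\[
\tfrac1n\,\P[\theta_e>\eta,\ \A_e]\le\tfrac2\eta\,\P[w_e\le\eta<\theta_e,\ \A_e]\le\tfrac2\eta\,\P[e\in T,\ w_e\le1,\ \A_e],
\]
and these terms sum to at most $2\eta n$.
\end{proof}

\subsection{Patches and pieces}

Let $(S,S',w)$ be a tie, and root both trees at~$x$. Their leaves are terminals, because they are optimal.

Cut the forest $S'\setminus S$ at every vertex of $V(S)$, and call the resulting subtrees the \emph{patches} of~$S'$. The leaves of a patch are its \emph{ends}, and they lie in $V(S)$. Its other vertices are \emph{inner}. They lie outside $V(S)$, and all their edges in $S'$ belong to the patch. The end nearest to $x$ in $S'$ is the \emph{top} end, and the others are \emph{lower} ends. Let $j_P\ge1$ be the number of lower ends of a patch~$P$, and call $P$ \emph{small} if $j_P\le3$. Patches of $S$ are defined in the same way. Let $\mathcal P$ and $\mathcal P'$ be the sets of patches of $S$ and of~$S'$.

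The \emph{pieces} are the components of the graph with vertex set $V(S)\cap V(S')$ and edge set $S\cap S'$. Consider a piece not containing $x$. Its highest vertex in $S'$ is a lower end of exactly one patch of $S'$, and every lower end arises in this way. The same holds for $S$. So the number $Z$ of pieces not containing $x$ satisfies
\[
Z=\sum_{P\in\mathcal P'}j_P=\sum_{P\in\mathcal P}j_P\le|S'\setminus S| .
\]

\begin{lemma}\label{euler}
$\nu\bigl[\sum_{P\in\mathcal P'}(j_P-3)\bigr]\le o(n)$.
\end{lemma}

\begin{proof}
Choose in turn a large $\ell$, a large $A$, a small $\eps$, and $\rho$ as in Lemma~\ref{size}. Call an edge \emph{heavy} if its weight exceeds~$A$. In a rooted tree, call an edge a \emph{fork} if it has more than $\ell$ vertices below it and shares its upper endpoint with another such edge. The edges with more than $\ell$ vertices below them form a subtree with at most $n/\ell$ leaves, so there are at most $2n/\ell$ forks.

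For a tie, let $F_1$ count the forks of $S'$ lying in $S'\setminus S$. Let $F_2$ count the edges of $S'\setminus S$ that have a heavy edge of $S'$ below them within distance~$\ell$. Let $F_3$ count the heavy edges of $S\sd S'$.

Call a piece \emph{good} if it avoids $x$, has at most $\ell$ vertices, and has no heavy edge. Let $g$ be the number of good pieces. If $a\ge2$ lower ends of a patch of $S'$ lie in pieces with more than $\ell$ vertices, then the patch contains at least $a$ forks. A piece that avoids $x$, has at most $\ell$ vertices, and contains a heavy edge hangs from an edge counted by $F_2$. Therefore
\begin{equation}\label{goodpieces}
g\ge Z-|\mathcal P'|-F_1-F_2 .
\end{equation}

Let $Y$ be the subgraph of $S\cup S'$ induced by the vertices of the good pieces and the inner vertices of all patches. It has $v(Y)\le(\ell+1)|S\sd S'|$ vertices. We compute $e(Y)-v(Y)$, its number of edges minus its number of vertices. Each good piece contributes $-1$. A patch with $a$ ends in good pieces contributes at least $a-1$; this holds also for a patch consisting of one edge. Each good piece contains an end of a patch of $S$ and an end of a patch of~$S'$. Hence
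\[
e(Y)-v(Y)\ge-g+2g-|\mathcal P|-|\mathcal P'| .
\]
Call the tie \emph{regular} if its weights are $(A,\eps,\rho)$-sparse and $(\ell+1)|S\sd S'|\le\rho n$. For a regular tie, $e(Y)-v(Y)\le\eps\,v(Y)+F_3$. Combining these bounds with \eqref{goodpieces}, we find that every tie satisfies
\[
Z\le|\mathcal P|+2|\mathcal P'|+F_1+F_2+F_3+\eps(\ell+1)|S\sd S'|+|S'\setminus S|\,\one\{\text{not regular}\}.
\]

Now integrate against $\nu$. By symmetry $\nu[|\mathcal P|]=\nu[|\mathcal P'|]$. Each remaining term can be made an arbitrarily small multiple of $n$, as follows.
\begin{itemize}
\item The tree $T$ has at most $2n/\ell$ forks, so Lemma~\ref{rare} handles $F_1$ when $\ell$ is large.
\item At most $\ell W/A$ edges of $T$ have a heavy edge below them within distance $\ell$, and $\E W=O(n)$. So Lemma~\ref{rare} handles $F_2$ when $A$ is large. Heavy edges have small mass, which handles $F_3$.
\item We have $\nu[|S\sd S'|]\le2n$, which handles the next term when $\eps$ is small.
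\item By \eqref{S}, the expected number of $e\in T$ with $(\ell+1)|X_e|>\rho n$ is $o(n)$. If $w_e\le1$ and the tie at $e$ is not sparse, then the actual weights are not sparse, and this has probability $o(1)$. So by Lemma~\ref{rare} the last term integrates to $o(n)$.
\end{itemize}
Thus $\nu[Z]\le3\,\nu[|\mathcal P'|]+o(n)$, which is the claim.
\end{proof}

\subsection{Many small patches}

Let $M$ be the $\nu$-integral of the number of small patches of~$S'$.

\begin{proposition}\label{many}
$M\ge m/40$ for large~$n$.
\end{proposition}

\begin{proof}
Let $u$ be a terminal other than a hub, let $v$ be a non-terminal, and let $e=uv$. Then $T_e^+\setminus\{e\}$ is the minimum Steiner tree of the multigraph in which $u$ and $v$ are merged into one terminal. By symmetry, with probability at least $1/2$ it uses an edge originating at~$v$.

In that case $\theta_e>0$. Indeed, after the merger $T_e^-$ contains a Steiner tree, so $\theta_e\ge0$, with equality only if $T_e^-=T_e^+\setminus\{e\}$. Equality is impossible, since $T_e^-$ would contain both $u$ and $v$, and $T_e^+$ would have a cycle.

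By tightness, $\phi_e(\theta_e)=(1-o(1))/n$ in probability on the event $\theta_e>0$. So by \eqref{transport}, the edges with a terminal endpoint have mass at least
\[
(1-o(1))\frac{(m-2)(n-m)}{2n}\ge\frac m3 .
\]
A terminal in a patch must be one of its ends, so a patch $P$ contains at most $j_P+1$ such edges. For every $j\ge1$ we have $j+1\le5(j-3)+12\cdot\one\{j\le3\}$. Lemma~\ref{euler} now gives $m/3\le12M+o(n)$.
\end{proof}

\section{Counting small patches}\label{counting}

We now bound $M$ from above by a first moment calculation. Corollary~\ref{tailbound} controls gains only up to $L/2$, so we examine only the top part of each patch.

\subsection{Certificates}

Fix $r$ and $A$, and let $t_0=L/10$. Cut a rooted tree at each vertex that has two or more children, and call the resulting paths \emph{segments}. A segment is \emph{final} if it ends at a leaf. (The root does not count as a leaf.)

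A \emph{candidate} at a vertex $u$ is a tree $P$ rooted at $u$ such that:
\begin{itemize}
\item $P$ contains no hub, and has between $1$ and $r$ edges, each of weight at most $A$;
\item $P$ has $j\le3$ leaves $z_1,\dots,z_j$, and the set $J$ of its other vertices contains no terminal.
\end{itemize}
Let $s_i$ be the weight of the final segment ending at $z_i$, let $\tau$ be the total weight of the non-final segments, and put $\lambda_i=b^J_{z_i}-s_i$. The candidate is a \emph{certificate} if the following hold.
\begin{enumerate}
\item[(C1)] Each non-final segment has weight at most $t_0$.
\item[(C2)] For each $i$, either $s_i\le t_0$ and $z_i\in V(T^J)$, or $s_i>t_0$ and the segment has weight at most $t_0$ without its last edge.
\item[(C3)] $\lambda_i\ge-1$ for each $i$, and $\tau\le1+\sum_i\lambda_i$.
\item[(C4)] $|V(T^J)|\le qn$, and \eqref{tb} holds for $J$.
\end{enumerate}

\begin{lemma}\label{certificates}
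The expected number of certificates at $u$ is at most $CL^{-2}$, where $C$ does not depend on $r$ or~$A$.
\end{lemma}

\begin{proof}
Fix the shape of $P$ and the vertices of $J$, and condition on the graph with $J$ removed. We may assume that it satisfies (C4). Each edge of $P$ has density at most $1/n$, and each vertex other than $u$ can be chosen in at most $n$ ways. So we get an upper bound by integrating the edge weights against Lebesgue measure and choosing the leaves independently and uniformly. Summed over the number of its edges, a segment of weight $s$ has density $\sum_{k\ge1}s^{k-1}/(k-1)!=e^s$.

Let $a_i=\min(\lfloor\lambda_i\rfloor,\lceil2t_0\rceil)$, which is an integer between $-1$ and $\lceil2t_0\rceil$. We bound the contribution of a final segment with $\lambda_i\ge a$, for $a$ in this range. The first alternative in (C2) contributes at most $qe^{t_0}$. This is at most $\sigma e^{-a}$ for small $\alpha$, since $qe^{3t_0}=40L\alpha^{7/10}$.

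For the second alternative, integrate first over the last edge and the choice of $z_i$. As $t_0+a\in[L/20,L/2]$, by \eqref{tb} this gives at most
\[
\int_{t_0}^{t_0+A}Q_n^J([s+a,\infty))\,ds\le\sigma e^{-t_0-a}.
\]
The earlier edges, if there are any, contribute a factor of at most $e^{t_0}$ in total. So each final segment contributes at most $2\sigma e^{-a_i}$.

There are at most $j-1$ non-final segments, so $\tau\le2t_0$. Together with (C3) this gives $\tau\le4+\sum_ia_i$, whether or not some $a_i$ has been capped. The non-final segments therefore contribute at most $C\exp(\sum_ia_i)$ when $j=2$, and at most $Ct_0\exp(\sum_ia_i)$ when $j=3$. Each $a_i$ takes at most $L$ values. Summing over them, the cases $j=1,2,3$ contribute at most
\[
C\sigma+C\sigma^2L^2+C\sigma^3L^4\le CL^{-2}.\qedhere
\]
\end{proof}

\subsection{Few small patches}

\begin{proposition}\label{few}
$M\le Cm/L$ for large $n$.
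\end{proposition}

\begin{proof}
Fix $\eps>0$. Patches with more than $r$ edges contribute at most $n/r$ to~$M$. Patches containing a hub, or an edge heavier than $A$, contribute at most the mass of such edges. Choose $r$ and $A$ so that these contributions total at most $\eps n$.

We count each remaining small patch by the edge $uv$ at its top end $v$. By \eqref{transport},
\begin{equation}\label{Mbound}
M\le n\,\P[\mathcal E]+\eps n .
\end{equation}
Here $(u,v)$ is a uniformly random ordered pair of distinct non-hub vertices. The event $\mathcal E$ is that $\theta_{uv}>0$ and that, in the tie $(T_{uv}^-,T_{uv}^+)$, the edge $uv$ belongs to one of the remaining small patches, with top end~$v$.

The following statements hold w.h.p.
\begin{enumerate}
\item[(1)] $T=T_{uv}^-$ and $|V(T)|\le qn$.
\item[(2)] If $v\in V(T)$, then $\gamma_{uv}\ge b_u-\frac14$.
\item[(3)] For every candidate at $u$, \eqref{tb} holds, and $|b^J(B)-\sum_{z\in B}b_z^J|\le\frac14$ for every set $B$ of its leaves.
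\end{enumerate}
Statement (2) is Proposition~\ref{additive}(ii). For (3), the expected number of candidates is bounded, and the edges of a candidate are independent of the graph with $J$ removed. So by Proposition~\ref{additive}(i) and Corollary~\ref{tailbound}, the expected number of candidates violating (3) is $o(1)$.

Suppose that $\mathcal E$ and (1)--(3) hold. Then $v\in V(T)$. We claim that either $u\in V(T)$ or there is a certificate at~$u$.

Assume that $u\notin V(T)$. Remove $v$ from the patch, and root the rest at~$u$. Going down from $u$, whenever the weight traversed along a segment first exceeds $t_0$, delete everything below the vertex just reached. The result $P$ is a candidate satisfying (C1). Its set $J$ consists of inner vertices of the patch, so $T^J=T$ and $W^J=W$. Conditions (C2) and (C4) follow.

To check (C3), let $B$ be the set of leaves of~$P$. The edges of $T_{uv}^+$ at $J$ are exactly $uv$ and the edges of~$P$. Delete $J$ from $T_{uv}^+$, and join each vertex of $B$ to $x$ by a free edge. This gives a Steiner tree of weight $W-\theta_{uv}-\wt(P)$ avoiding~$J$. Hence
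\begin{equation}\label{down}
b^J(B)\ge\wt(P)+\theta_{uv}.
\end{equation}
By (3), this implies $\tau\le\frac14+\sum_i\lambda_i$.

Next, a free edge $xu$ lets us connect $B\setminus\{z_i\}$ to $x$ along $P$ without using the $i$th final segment. Hence
\[
b_u\ge b^J(B\setminus\{z_i\})-\wt(P)+s_i .
\]
By (2) we have $\theta_{uv}\ge\gamma_{uv}\ge b_u-\frac14$. Combining these with \eqref{down} and (3), we get
\[
s_i\le b^J(B)-b^J(B\setminus\{z_i\})+\tfrac14\le b^J_{z_i}+\tfrac34 .
\]
So (C3) holds, and the claim is proved.

The event that $u\in V(T)$ or there is a certificate at $u$ does not involve~$v$. By Lemma~\ref{certificates}, it has probability at most $q+CL^{-2}+o(1)$. Given $u$ and the weights, the probability that $v\in V(T)$ is at most $q+o(1)$ when $|V(T)|\le qn$. Therefore
\[
\P[\mathcal E]\le q\,(q+CL^{-2})+o(1)\le C\alpha/L+o(1).
\]
Taking $\eps=\alpha/L$ in \eqref{Mbound} completes the proof.
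\end{proof}

\section{Proofs of the theorems}\label{proofs}

We return to the original measure $\P$, with weights still multiplied by~$n$.

\begin{proof}[Proof of Theorem~\ref{main}]
The constant in Proposition~\ref{few} is absolute. So there is an $\alpha_0>0$ such that Propositions~\ref{many} and~\ref{few} contradict each other whenever $\alpha\le\alpha_0$. For such $\alpha$, hypothesis \eqref{S} fails along every sequence. Thus for some $\delta>0$ and all large $n$,
\[
\E\sum_{e\in T}|X_e|\ge5\delta n^2 .
\]
The sum is always at most $2n^2$. It is at most $3\delta n^2$ if fewer than $\delta n$ edges $e\in T$ have $|X_e|\ge\delta n$. Hence, with probability at least $\delta$, there are at least $\delta n$ such edges. For $e\in T$ we have $X_e=T\sd T_e^-$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{glass}(a)]
If the statement fails, then $\gamma_{\{e,f\}}-\gamma_e-\gamma_f\to0$ in probability along some sequence. Let $\hat w$ be $w$ with $w_f$ replaced by $1/n$. Then $\gamma_e(\hat w)$ is within $1/n$ of $\gamma_{\{e,f\}}-\gamma_f$. So $np(\theta_e(\hat w))-np(\theta_e(w))\to0$ in probability.

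Lemma~\ref{reconnect} bounds the moments of both terms, so this convergence also holds in $L^1$. Summing over $e$ gives $\E|T(\hat w)\sd T(w)|=o(n)$. But $T(\hat w)=T_f^+$ when $\theta_f>1/n$, and w.h.p.\ $T(w)=T_f^-$. This gives \eqref{Sp}, which we have shown to be false.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{glass}(b)]
Suppose that $\E|T\sd T^{(s)}|=o(n)$ along some sequence, with $s=s(n)\ge1/n$. Fix $\eps>0$. The event $\mathcal D=\{|T\sd T^{(s)}|>\eps n\}$ has probability $o(1)$.

Let $N$ be either the number of resampled edges, or the number of resampled edges whose original weight is at most~$\eps$. In both cases $N$ is binomial with mean bounded away from $0$. By the Cauchy--Schwarz inequality, $\E[N\one_{\mathcal D}]=o(\E N)$. Thus for a uniformly random edge $e$,
\[
\P[\mathcal D\mid e\text{ is resampled}]\to0,\qquad \P[\mathcal D\mid e\text{ is resampled and }w_e\le\eps]\to0 .
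\]
Couple these two conditional laws so that they differ only in the original weight $w_e$. Then they have the same $T^{(s)}$. In the first, w.h.p.\ $T=T_e^-$. In the second, $T=T_e^+$ whenever $\theta_e>\eps$. By the triangle inequality, $\P[\theta_e>\eps,\ |X_e|>2\eps n]\to0$. Again this gives \eqref{Sp}, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{glass}(c)]
Let $\delta$ be as in Theorem~\ref{main}. By the moment bounds of \sref{reconnecting}, w.h.p.\ every threshold is at most $\sqrt n$. So with probability at least $\delta/2$, some pair $T,T_e^-$ shows that $\Xi_{\delta n}-2W\le\sqrt n$.

By Lemma~\ref{conc}, $\Xi_{\delta n}-2W$ has standard deviation at most $n^{1/2+o(1)}$. It is therefore at most $n^{2/3}$ w.h.p. The trees $S,S'$ attaining $\Xi_{\delta n}$ then have weights at most $W+n^{2/3}$, and satisfy $|S\sd S'|\ge\delta n-n^{2/3}$. One of them is at distance at least $\delta n/3$ from~$T$. In the original units, its excess weight is at most $n^{-1/3}$.
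\end{proof}

\begin{proof}[Proof of Theorem~\ref{glass}(d)]
We use the original units, and apply the slicing and splicing construction of \cite[Lemmas 3.1 and 3.2]{AFW}. Choose an integer $\Delta\to\infty$ with $\Delta\le\min(k-\log_2\log n,\log n)$, and let $\eps=\Delta^{-1/2}$. Write $w_e=\min(w'_e/(1-\eps),\,w''_e/\eps)$, where $w'$ and $w''$ are independent $\Exp(1)$ weights.

By part (c), w.h.p.\ there are two Steiner trees, determined by $w'$, at distance at least $\delta n$ and with $w'$-weight $W(w')+o(1)$. If either has diameter greater than $\Delta$, then the first lemma of \cite{AFW} cuts it into subtrees with diameters between $\lfloor\Delta/2\rfloor$ and~$\Delta$. The construction in the second lemma joins one vertex from each subtree into a tree of depth at most $\log_2\log n$ from the given root, with expected $w''$-weight $O(1/\Delta)$.

The two resulting trees have depth at most $k$, and each differs from its original in $O(n/\Delta)$ edges. W.h.p.\ their $w$-weights are at most $W(w')/(1-\eps)+o(1)$. By Lemma~\ref{conc} and $\E W=O(1)$, this is $W(w)+o(1)$ w.h.p.
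\end{proof}

\section{Open problems}

We have not estimated $\alpha_0$, and our proof by contradiction gives no value for~$\delta$. Is there a critical density $\alpha_c$ such that the conclusion of Theorem~\ref{main} holds for $\alpha<\alpha_c$ and fails for $\alpha>\alpha_c$? As $\alpha\to0$, does deleting a typical edge change almost all of the tree?

Theorem~\ref{glass} refutes the hypothesis behind the replica-symmetric calculation, but does not determine its error. It would be interesting to show that the predicted weight is wrong for small $\alpha$, and to find out how many steps of symmetry breaking the true answer involves.

Local algorithms cannot approximate the optimal tree, but they might still approximate its weight by finding a different near-optimal tree. We do not know whether, for fixed small $\alpha$, some polynomial-time algorithm finds a Steiner tree of weight $W+o(1)$.

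Finally, the algorithms of \cite{AFW} give asymptotically optimal spanning trees on either side of the critical depth. We do not know whether asymptotic essential uniqueness holds for spanning trees of depth $\log_2\log n+O(1)$.

\end{document}
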